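\documentclass[reqno,a4paper,12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\D{{\mathcal D}}
\newcommand{\one}{\mathbf 1}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Perfect sets and spectral measures]{Every perfect compact set is the support of a spectral measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{28A80, 42B05, 42A55, 46B15}
\keywords{Spectral measures, Fourier frames, Cantor measure, Riesz products}

\begin{abstract}
We prove that every perfect compact subset of $\R^d$ is the support of a measure with an orthonormal basis of exponentials. In fact, any compactly supported measure without atoms can be made spectral by changing its mass at scale $2^{-k}$ by a factor that grows arbitrarily slowly with $k$. In particular, the middle third Cantor set carries a spectral measure of full dimension, and we show that on this set the factor cannot be bounded. On the line, the spectrum can be made rationally independent and unique up to translation and reflection, which disproves the generalized Fuglede conjecture of Gabardo and Lai.
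\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{}
Put $e_\lambda(x)=e^{2\pi i\lambda\cdot x}$ and $E(\Lambda)=\{e_\lambda:\lambda\in\Lambda\}$. A Borel probability measure $\mu$ on $\R^d$ is \emph{spectral}, with \emph{spectrum} $\Lambda\subset\R^d$, if $E(\Lambda)$ is an orthonormal basis of $L^2(\mu)$. More generally, $E(\Lambda)$ is a \emph{Fourier frame} for a finite measure $\mu$ if, for some $0<A\le B<\infty$,
$$
A\|f\|_{L^2(\mu)}^2\le\sum_{\lambda\in\Lambda}|\langle f,e_\lambda\rangle_{L^2(\mu)}|^2\le B\|f\|_{L^2(\mu)}^2,\qquad f\in L^2(\mu).
$$
For absolutely continuous measures, spectrality is a very rigid property. Such a measure must be the normalized Lebesgue measure $\mathcal L_\Omega$ of a set $\Omega$ \cite{DL14}, and Fuglede's problem \cite{F74} asks how the spectrality of $\mathcal L_\Omega$ is related to tiling. If $\Omega$ is a convex body, the two properties are equivalent \cite{LM22}. If $\Omega\subset\R$ is bounded and has measure one, then every spectrum containing the origin is periodic \cite{IK13} and rational \cite{FS26}.

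\subsection{}
For an integer $b\ge3$, let $\mu_b$ be the distribution of $\sum_{j\ge1}2\eta_jb^{-j}$, where the $\eta_j\in\{0,1\}$ are independent fair digits, and let $C_b$ be its support. Jorgensen and Pedersen \cite{JP98} discovered that $\mu_b$ is spectral precisely when $b$ is even. Their construction was extended by Strichartz \cite{S00} and by {\L}aba and Wang \cite{LW02}, and Dutkay, Haussermann and Lai \cite{DHL19} carried it out for all Hadamard triples. Related constructions give spectral measures of any dimension in $[0,1]$ \cite{DS15} and arbitrarily sparse spectra \cite{DHL13,AL23}; see also \cite{LSX26} for the spectrality of a family of Salem measures.

These constructions rest on finite Hadamard matrices, and hence on exact arithmetic relations between points of the support. Gabardo and Lai \cite{GL14} conjectured that such structure is always present. Their \emph{generalized Fuglede conjecture} states that a compactly supported probability measure $\mu$ on $\R$ is spectral if and only if $\mu*\tau=\mathcal L_\Omega$ for some probability measure $\tau$ and some fundamental domain $\Omega$ of a lattice. It has been confirmed for a class of Cantor--Moran measures \cite{ALZ25}.

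\subsection{}
Strichartz \cite{S00} asked whether the middle third Cantor measure has at least a Fourier frame. De Dios Pont, Liehr and Taylor \cite{DLT26} answered this in the negative for every odd base, as did Fu, Song and Wang \cite{FSW26} independently. Further obstructions for self-similar measures appear in \cite{FW26,WT26,W26}. The surface measure on a sphere, and on many other curved hypersurfaces, has no Fourier frame either \cite{ILLW22,FL26}.

Each of these theorems is about one distinguished measure on a given set. They leave open the more basic question of which sets carry orthogonal Fourier series at all. We show that, for infinite compact sets, the only obstruction is an isolated point. Call a finite set \emph{spectral} if its normalized counting measure is spectral.

\begin{theorem}\label{thm:support}
A nonempty compact set $K\subset\R^d$ is the support of a spectral measure if and only if $K$ is perfect or $K$ is a finite spectral set.
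\end{theorem}

The spectral measure can moreover be made to imitate any measure we like. Let $\D_k$ be the family of half-open dyadic cubes of side $2^{-k}$. The following is the main result of the paper.

\begin{theorem}\label{thm:main}
Let $\nu$ be a compactly supported probability measure on $\R^d$ without atoms, and let $\omega_k\ge1$ be any sequence with $\omega_k\to\infty$. Then there is a spectral measure $\mu$ such that
\begin{equation}\label{eq:compare}
\omega_k^{-1}\nu(Q)\le\mu(Q)\le\omega_k\,\nu(Q)\qquad\text{for all }k\ge0\text{ and }Q\in\D_k .
\end{equation}
\end{theorem}

By \eqref{eq:compare}, the two measures have the same support. A ball of radius $r\ge2^{-k}$ is covered by cubes of $\D_k$ lying in the concentric ball of radius $(1+\sqrt d)r$. So if $\log\omega_k=o(k)$, then $\mu$ and $\nu$ have the same upper and lower local dimensions at every point. This has the following consequences.
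\begin{itemize}
\item The middle third Cantor set is the support of a spectral measure of dimension $\log2/\log3$, and the sphere $S^{d-1}$, $d\ge2$, is the support of a spectral measure of dimension $d-1$.
\item By Frostman's lemma, every Borel set carries spectral measures whose dimension is arbitrarily close to its Hausdorff dimension.
\item A spectral measure can have pieces of different dimensions, and it can have the multifractal spectrum of any compactly supported measure without atoms.
\item There are singular spectral measures whose support is an interval or a disk (see the end of Section \ref{sec:iteration}).
\end{itemize}

Theorem \ref{thm:main} is sharp, and the odd-base Cantor measures show this in a strong form.

\begin{theorem}\label{thm:sharp}
Let $b\ge3$ be odd. Every finite measure on $\R$ that admits a Fourier frame is singular with respect to $\mu_b$.
\end{theorem}

Thus, for $\nu=\mu_3$, neither inequality in \eqref{eq:compare} can hold with a bounded sequence $\omega_k$, even if $\mu$ is only required to have a Fourier frame. On the other hand, any sequence tending to infinity allows an orthonormal basis. Theorem \ref{thm:sharp} contains the theorem of \cite{DLT26}, and its proof is a localized version of the argument given there.

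\subsection{}
The spectra that we obtain need not have any arithmetic structure.

\begin{theorem}\label{thm:unique}
If $d=1$, then the measure $\mu$ in Theorem \ref{thm:main} can be chosen with the following properties.
\begin{enumerate}
\item It has a spectrum $\Lambda\ni0$ whose nonzero elements are linearly independent over $\Q$, and the real zeros of $\widehat\mu$ are exactly the nonzero elements of $\Lambda-\Lambda$.
\item The spectra of $\mu$ are exactly the sets $t+\Lambda$ and $t-\Lambda$, $t\in\R$.
\item There are no probability measure $\tau$ and fundamental domain $\Omega$ of a lattice for which $\mu*\tau=\mathcal L_\Omega$.
\end{enumerate}
\end{theorem}

Hence every perfect compact subset of $\R$ is the support of a counterexample to the generalized Fuglede conjecture. Also, the rationality theorem of \cite{FS26} has no analogue for measures.

Power Fourier decay can be retained too, with a loss in the exponent that we do not claim to be necessary.

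\begin{theorem}\label{thm:decay}
Let $\nu$ be a compactly supported probability measure on $\R^d$ with $\widehat\nu(\xi)=O(|\xi|^{-\beta})$, where $0<\beta<1$. For every $0<\gamma<\beta/3$ there is a spectral measure $\mu$ with $\supp\mu=\supp\nu$ and $\widehat\mu(\xi)=O(|\xi|^{-\gamma})$.
\end{theorem}

In particular, a compact set carries a spectral measure with power Fourier decay if and only if it has positive Fourier dimension. This applies to spheres.

\subsection{}
We build the measure and the basis together, one frequency at a time. Let $h$ be a small bounded function, and multiply the current measure by
$$
1+\overline h\,e_\lambda+h\,e_{-\lambda}.
$$
For most large $\lambda$, this hardly changes the integrals of finitely many given functions, while the inner product of $e_\lambda$ with each of them becomes almost that of $h$. A small correction makes both statements exact. We take for $h$ a multiple of the part of a test function that the exponentials chosen so far fail to represent. The new exponential is then orthogonal to the old ones and captures a portion of that part. At step $n$ the portion is of order $1/n$, and completeness follows from the divergence of the harmonic series.

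The factors above are modelled on classical Riesz products \cite{K04}, and the choice of $h$ resembles the weak greedy algorithms of approximation theory \cite{T00}. The proof of Theorem \ref{thm:decay} also uses the Rudin--Shapiro polynomials \cite{R59}. Non-orthogonal Fourier expansions for arbitrary singular measures on the circle were obtained by Herr and Weber \cite{HW17} by a different method.

\subsection{Usage of Large Language Models}
This paper was written by a large language model. Its proofs have not been formalized.

\section{Preliminaries}

\subsection{}
We write $\langle f,g\rangle_\sigma=\int f\overline g\,d\sigma$, $\|f\|_\sigma^2=\langle f,f\rangle_\sigma$ and $\widehat\sigma(\xi)=\int e_{-\xi}\,d\sigma$. A trigonometric polynomial is a finite linear combination of functions $e_\xi$, $\xi\in\R^d$. A measurable set $G\subset\R^d$ has \emph{density one} if $|G\cap B(0,R)|/|B(0,R)|\to1$ as $R\to\infty$. Finite intersections and dilates of such sets again have density one.

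Wiener's lemma says that the averages of $|\widehat\tau|^2$ over $B(0,R)$ tend to zero when $\tau$ has no atoms. We use it in the following form.

\begin{lemma}\label{lem:wiener}
If $\tau$ is a finite complex measure on $\R^d$ without atoms and $\varepsilon>0$, then $\{\lambda:|\widehat\tau(\lambda)|<\varepsilon\}$ has density one.
\end{lemma}

The next lemma will turn approximate identities into exact ones.

\begin{lemma}\label{lem:solve}
Let $u_1,\ldots,u_p\in L^2(\sigma)$ satisfy
$$
\sum_{j=1}^p|\langle u_j,u_l\rangle_\sigma-\delta_{jl}|\le\delta\le\tfrac12,\qquad 1\le l\le p .
$$
For every $c^0\in\C^p$ there is a unique $c\in\C^p$ such that $g=\sum_jc_ju_j$ satisfies $\langle g,u_l\rangle_\sigma=c^0_l$ for all $l$. Moreover, $\|c-c^0\|_q\le2\delta\|c^0\|_q$ for $q=1$ and $q=\infty$.
\end{lemma}

\begin{proof}
The equations read $(I+H)c=c^0$, where $H$ is Hermitian and its absolute row sums are at most $\delta$. Thus $H$ has norm at most $\delta$ on $\ell^1$ and on $\ell^\infty$, and the Neumann series gives the claim.
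\end{proof}

\subsection{}
For $n\ge1$, let $\iota(n)$ be the positive integer for which $n$ is an odd multiple of $2^{\iota(n)-1}$. Then $\iota(n)\le n$, and $\sum_{n:\,\iota(n)=i}1/n=\infty$ for each $i\ge1$. At step $n$ of our constructions we will work on test function number $\iota(n)$.

\begin{lemma}\label{lem:greedy}
Let $\Lambda$ be the union of finite sets $\Lambda_1\subset\Lambda_2\subset\cdots$, and let $E(\Lambda)$ be orthonormal in $L^2(\mu)$. For $f\in L^2(\mu)$ put $r_n=f-\sum_{\lambda\in\Lambda_n}\langle f,e_\lambda\rangle_\mu e_\lambda$. Suppose that for some $i\ge1$ and $C>0$,
$$
\sum_{\lambda\in\Lambda_{n+1}\setminus\Lambda_n}|\langle f,e_\lambda\rangle_\mu|^2\ge\frac{\|r_n\|_\mu^4}{Cn}\qquad\text{whenever }\iota(n)=i .
$$
Then $f$ lies in the closed span of $E(\Lambda)$.
\end{lemma}

\begin{proof}
Let $\rho$ be the distance from $f$ to the closed span, so that $\|r_n\|_\mu\ge\rho$ for all $n$. Bessel's inequality gives $\|f\|_\mu^2\ge\rho^4\sum_{\iota(n)=i}1/(Cn)$, and therefore $\rho=0$.
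\end{proof}

\section{Adding one frequency}

The following proposition allows an exponential to take the place of an arbitrary small function, as far as finitely many inner products are concerned.

\begin{proposition}\label{prop:step}
Let $\sigma$ be a probability measure on $\R^d$ without atoms. Let $V\subset L^\infty(\sigma)$ be a finite-dimensional space that contains $1$ and is closed under conjugation, and let $h\in V$ satisfy $|h|\le1/5$. For every $\lambda$ in a set of density one there is a function $g$ with $1/2\le g\le3/2$ such that $\sigma'=g\sigma$ satisfies
\begin{equation}\label{eq:step}
\int\varphi\,d\sigma'=\int\varphi\,d\sigma,\qquad
\langle e_\lambda,\varphi\rangle_{\sigma'}=\langle h,\varphi\rangle_\sigma\qquad(\varphi\in V).
\end{equation}
\end{proposition}

\begin{proof}
Choose real-valued functions $\varphi_1,\ldots,\varphi_m$ forming an orthonormal basis of $V$ in $L^2(\sigma)$, and put
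$$
u_{j,i}=e_{j\lambda}\varphi_i,\qquad j\in\{-1,0,1\},\quad1\le i\le m .
$$
For fixed $j$ these functions are orthonormal. For $j\ne j'$, the inner product $\langle u_{j,i},u_{j',i'}\rangle_\sigma$ is the Fourier transform of $\varphi_i\varphi_{i'}\sigma$ at $\pm\lambda$ or $\pm2\lambda$. By Lemma \ref{lem:wiener}, for any $0<\delta\le1/2$ the hypothesis of Lemma \ref{lem:solve} holds for all $\lambda$ in a set of density one.

Now consider
$$
g^0=1+\overline h\,e_\lambda+h\,e_{-\lambda}=\sum_{j,i}c^0_{j,i}u_{j,i},
$$
where
$$
c^0_{0,i}=\int\varphi_i\,d\sigma,\qquad c^0_{-1,i}=\int h\varphi_i\,d\sigma,\qquad c^0_{1,i}=\overline{c^0_{-1,i}} .
$$
The vector $c^0$ does not depend on $\lambda$. Let $g$ be the function that Lemma \ref{lem:solve} associates with $c^0$. Since $\overline{u_{j,i}}=u_{-j,i}$ and $\overline{c^0_{j,i}}=c^0_{-j,i}$, the function $\overline g$ solves the same equations, so $g$ is real. Also,
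$$
\|g-g^0\|_{L^\infty(\sigma)}\le2\delta\|c^0\|_1\max_i\|\varphi_i\|_{L^\infty(\sigma)}\le\tfrac1{10}
$$
if $\delta$ is small enough. As $|g^0-1|\le2/5$, we get $1/2\le g\le3/2$.

The equations $\langle g,u_{j,i}\rangle_\sigma=c^0_{j,i}$ for $j=0$ and $j=-1$ are the two identities in \eqref{eq:step} for $\varphi=\varphi_i$. The general case follows by linearity.
\end{proof}

\section{The iteration argument}\label{sec:iteration}

\subsection{}
Fix $\nu$ and $(\omega_k)$ as in Theorem \ref{thm:main}, and let $K=\supp\nu$. Enumerate the cubes of $\bigcup_{k\ge0}\D_k$ as $Q_1,Q_2,\ldots$. For a dyadic cube $Q$, let $Q^{(k)}$ be the union of the cubes of $\D_k$ whose closures lie in $Q$. These sets increase to $Q$ as $k\to\infty$.

For a finite set $F\subset\R^d$ with $0\in F=-F$, define
$$
W(F,k)=\Span\{\one_Qe_\xi:\ Q\in\D_k,\ \xi\in F\},
$$
regarded as a space of functions on $K$. It is finite-dimensional, contains $1$, is closed under conjugation, and increases with $F$ and $k$.

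We construct probability measures $\mu_n$, frequencies $\lambda_n$ and integers $k_n$, starting from $\mu_1=\nu$, $\lambda_1=0$ and $k_0=0$. Write $\Lambda_n=\{\lambda_1,\ldots,\lambda_n\}$. Suppose that $\mu_n$ is equivalent to $\nu$ and that $e_{\lambda_1},\ldots,e_{\lambda_n}$ are orthonormal in $L^2(\mu_n)$. We first choose $k_n>k_{n-1}$ such that
\begin{enumerate}
\item[(K1)] each of $Q_1,\ldots,Q_n$ is a union of cubes of $\D_{k_n}$;
\item[(K2)] $\mu_n(Q_i\setminus Q_i^{(k_n)})\le1/n$ for $i\le n$;
\item[(K3)] $\omega_k\ge4^n$ for all $k>k_n$.
\end{enumerate}
Every sufficiently large integer has these properties. Next, we put
$$
W_n=W(\Lambda_n-\Lambda_n,k_n),\qquad f_n=\one_{Q_{\iota(n)}},
$$
and
$$
r_n=f_n-\sum_{j=1}^n\langle f_n,e_{\lambda_j}\rangle_{\mu_n}e_{\lambda_j},\qquad h_n=\frac{r_n}{10\sqrt n}.
$$
The functions $f_n$, $e_{\lambda_j}$ and $h_n$ belong to $W_n$. By the inequalities of Bessel and Cauchy--Schwarz, $|r_n|\le1+\sqrt n\le2\sqrt n$, so $|h_n|\le1/5$. Proposition \ref{prop:step}, applied to $\mu_n$, $W_n$ and $h_n$, therefore provides $\lambda_{n+1}$ and $\mu_{n+1}$ such that
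\begin{enumerate}
\item[(M1)] $\mu_{n+1}=g_n\mu_n$ with $1/4\le g_n\le4$;
\item[(M2)] $\int\varphi\,d\mu_{n+1}=\int\varphi\,d\mu_n$ for all $\varphi\in W_n$;
\item[(M3)] $\langle e_{\lambda_{n+1}},\varphi\rangle_{\mu_{n+1}}=\langle h_n,\varphi\rangle_{\mu_n}$ for all $\varphi\in\{f_n\}\cup E(\Lambda_n)$.
\end{enumerate}
The extra room in (M1) will be used in Section \ref{sec:unique}.

By (M2), $\mu_{n+1}$ is a probability measure for which $E(\Lambda_n)$ is still orthonormal. Since $h_n$ is orthogonal to $E(\Lambda_n)$ in $L^2(\mu_n)$, (M3) shows that $e_{\lambda_{n+1}}$ is orthogonal to $E(\Lambda_n)$ in $L^2(\mu_{n+1})$. Hence the induction continues. The next two propositions hold for any sequence satisfying (K1)--(K3) and (M1)--(M3).

\begin{proposition}\label{prop:limit}
There is a probability measure $\mu$ on $K$ such that
\begin{equation}\label{eq:frozen}
\int\varphi\,d\mu=\int\varphi\,d\mu_n\qquad\text{for all }n\ge1\text{ and }\varphi\in W_n .
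\end{equation}
\end{proposition}

\begin{proof}
The spaces $W_n$ increase, so (M2) gives $\int\varphi\,d\mu_l=\int\varphi\,d\mu_n$ for $\varphi\in W_n$ and $l\ge n$. In particular, for each dyadic cube $Q$ the sequence $\mu_l(Q)$ is eventually equal to a constant $m(Q)$. Let $\mu$ be a weak limit point of $(\mu_l)$.

Let $Q=Q_i$ and $l\ge n\ge i$. By (K1) and (K2),
$$
\mu_l(Q^{(k_n)})=\mu_n(Q^{(k_n)})\ge m(Q)-1/n .
$$
The closure of $Q^{(k_n)}$ is a compact subset of $Q$, so $\mu(Q)\ge m(Q)-1/n$. Letting $n\to\infty$ gives $\mu(Q)\ge m(Q)$. Both sides have sum $1$ over the finitely many cubes of $\D_k$ that meet $K$. Therefore $\mu(Q)=m(Q)$ for every dyadic cube.

Each function $\one_Qe_\xi$ is a uniform limit of dyadic step functions. It follows that $\int_Qe_\xi\,d\mu_l\to\int_Qe_\xi\,d\mu$, which proves \eqref{eq:frozen}.
\end{proof}

\begin{proposition}\label{prop:spectral}
The measure $\mu$ satisfies \eqref{eq:compare}, and $\Lambda=\{\lambda_n:n\ge1\}$ is a spectrum of $\mu$.
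\end{proposition}

\begin{proof}
Let $Q\in\D_k$, and let $n\ge1$ be the least index with $k\le k_n$. By \eqref{eq:frozen} and (M1),
$$
4^{1-n}\nu(Q)\le\mu(Q)=\mu_n(Q)\le4^{n-1}\nu(Q).
$$
If $n\ge2$, then $k>k_{n-1}$, and (K3) gives $\omega_k\ge4^{n-1}$. If $n=1$, then $\omega_k\ge1=4^{n-1}$ by assumption. This proves \eqref{eq:compare}.

Since $e_{\lambda_j-\lambda_l}\in W_n$ for $j,l\le n$, the system $E(\Lambda)$ is orthonormal in $L^2(\mu)$.

To prove completeness, fix $i$, put $f=\one_{Q_i}$, and let $\iota(n)=i$, so that $f_n=f$. The functions $fe_{-\lambda_j}$ with $j\le n$, and the function $|r_n|^2$, belong to $W_n$. By \eqref{eq:frozen},
$$
r_n=f-\sum_{j=1}^n\langle f,e_{\lambda_j}\rangle_\mu e_{\lambda_j}\qquad\text{and}\qquad\|r_n\|_\mu=\|r_n\|_{\mu_n}.
$$
Moreover, $fe_{\lambda_{n+1}}\in W_{n+1}$. Hence \eqref{eq:frozen} and (M3) give
$$
\langle e_{\lambda_{n+1}},f\rangle_\mu=\langle e_{\lambda_{n+1}},f\rangle_{\mu_{n+1}}=\frac{\langle r_n,f\rangle_{\mu_n}}{10\sqrt n}=\frac{\|r_n\|_\mu^2}{10\sqrt n}.
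$$
By Lemma \ref{lem:greedy}, $f$ lies in the closed span of $E(\Lambda)$. The indicators of dyadic cubes span a dense subspace of $L^2(\mu)$, so $E(\Lambda)$ is complete.
\end{proof}

\subsection{}
We can now prove the first two theorems.

\begin{proof}[Proof of Theorems \ref{thm:support} and \ref{thm:main}]
Theorem \ref{thm:main} is Proposition \ref{prop:spectral}.

Let $K$ be perfect. Every nonempty relatively open subset of $K$ contains a homeomorphic copy of the Cantor space, and so carries a probability measure without atoms. A convex combination of such measures over a countable base is a measure $\nu$ without atoms whose support is $K$. Theorem \ref{thm:main} then gives a spectral measure with support $K$. A finite spectral set is the support of a spectral measure by definition.

Conversely, let $K$ be the support of a measure $\mu$ with spectrum $\Lambda$, and suppose that $K$ is not perfect. Then $\mu$ has an atom. If $x$ is any atom, Parseval's identity for $\one_{\{x\}}$ reads $\#\Lambda\cdot\mu(\{x\})^2=\mu(\{x\})$. Thus $\Lambda$ is finite, so $K$ is finite, and all points of $K$ have the same mass.
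\end{proof}

Since $\lambda_{n+1}$ can be taken anywhere in a set of density one, the spectrum can be as sparse as we wish. If it has density zero, then $\mu$ is singular with respect to Lebesgue measure. Indeed, a nonzero absolutely continuous part would make $E(\Lambda)$ a Fourier frame on some set of positive Lebesgue measure, contrary to Landau's density theorem; see \cite{HLL13}.

\section{Measures with a unique spectrum}\label{sec:unique}

In this section $d=1$. A generic curve in the plane avoids the origin, and we use this to remove all zeros of the Fourier transform that orthogonality does not force.

\begin{lemma}\label{lem:zeros}
Let $\sigma$ be a probability measure on $K$ without atoms, let $F\subset\R$ be finite with $0\in F=-F$, and let $k\ge0$. There is a function $\psi$ with $-1/2\le\psi\le1/2$ such that $\sigma_\psi=(1+\psi)\sigma$ has the following properties.
\begin{enumerate}
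\item $\int\varphi\,d\sigma_\psi=\int\varphi\,d\sigma$ for all $\varphi\in W(F,k)$.
\item $\widehat{\sigma_\psi}$ has no zero in $\R\setminus F$, and its derivative has no zero in $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $W=W(F,k)$, and let $X$ be the Banach space of real functions in $L^\infty(\sigma)$ that are orthogonal to $W$. Property (1) holds for every $\psi\in X$. We show that (2) holds on a residual subset of $X$.

We begin with two observations. First, if $u$ is a bounded real function that does not agree $\sigma$-almost everywhere with an element of $W$, then $\int u\psi\,d\sigma\ne0$ for some $\psi\in X$. Indeed, we can take for $\psi$ the difference between $u$ and its orthogonal projection onto $W$.

Second, no element of $W$ agrees $\sigma$-almost everywhere with $\Re(ce_{-\xi})$, where $c\ne0$ and $\xi\notin F$, or with $xe_{-\xi}(x)$, where $\xi\in\R$. Otherwise that function would agree with a trigonometric polynomial with frequencies in $F$ on an uncountable subset of some $Q\in\D_k$. By analyticity the two would agree on $\R$, which is impossible.

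Let $\xi_0\notin F$. By these observations, the real-linear map $\psi\mapsto\widehat{\psi\sigma}(\xi_0)$ from $X$ to $\C$ is onto. Choose $\psi_1,\psi_2\in X$ that are mapped to $1$ and $i$. On a small closed interval $J$ centred at $\xi_0$, the numbers $\widehat{\psi_1\sigma}(\xi)$ and $\widehat{\psi_2\sigma}(\xi)$ remain linearly independent over $\R$. Thus, for fixed $\psi\in X$ and $\xi\in J$, the equation
$$
\widehat{\sigma_\psi}(\xi)+t_1\widehat{\psi_1\sigma}(\xi)+t_2\widehat{\psi_2\sigma}(\xi)=0
$$
has exactly one solution $t(\xi)\in\R^2$, which depends smoothly on $\xi$. The curve $t(J)$ has area zero, so there are arbitrarily small $t\in\R^2$ outside it. Hence the open set of those $\psi\in X$ for which $\widehat{\sigma_\psi}$ has no zero in $J$ is dense. Countably many such intervals cover $\R\setminus F$.

Finally, let $\xi\in F$. Applying the first observation to the real or imaginary part of $xe_{-\xi}(x)$, we see that the continuous affine map $\psi\mapsto(\widehat{\sigma_\psi})'(\xi)$ is not constant. It is therefore nonzero on an open dense subset of $X$. Baire's theorem now gives $\psi\in X$ with $\|\psi\|_\infty\le1/2$ satisfying (2).
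\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
(1) We make three changes to the construction of Section \ref{sec:iteration}. First, we choose $\lambda_{n+1}$ outside the countable set $\Span_\Q\Lambda_n$.

Second, let $\sigma'$ be the measure given by Proposition \ref{prop:step} at step $n$. We apply Lemma \ref{lem:zeros} to $\sigma'$ with $F=\Lambda_{n+1}-\Lambda_{n+1}$ and $k=k_n$, and call the result $\mu_{n+1}$. The space $W(F,k_n)$ contains $W_n$, the function $f_ne_{\lambda_{n+1}}$, and the functions $e_{\lambda_{n+1}-\lambda_j}$ with $j\le n$. So (M1)--(M3) still hold. The real zeros of $\widehat{\mu_{n+1}}$ are now exactly the points of $F\setminus\{0\}$, and they are simple.

Third, we take $k_{n+1}$ so large that the following holds: if a probability measure $\mu$ on $K$ agrees with $\mu_{n+1}$ on $\D_{k_{n+1}}$ and $\widehat\mu$ vanishes on $F\setminus\{0\}$, then $\widehat\mu$ has no other zero in $[-n,n]$. To see that this is possible, note that on any fixed bounded interval the $C^1$ distance between $\widehat\mu$ and $\widehat{\mu_{n+1}}$ is $O(2^{-k_{n+1}})$. Once this distance is small, the real part of $\widehat\mu/(\widehat{\mu_{n+1}})'(z)$ is strictly increasing on a fixed neighbourhood of each $z\in F\setminus\{0\}$. On the rest of $[-n,n]$, the function $|\widehat{\mu_{n+1}}|$ is bounded away from zero.

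By \eqref{eq:frozen}, the limit measure $\mu$ satisfies these hypotheses for every $n$. Together with Proposition \ref{prop:spectral}, this proves (1).

(2) Translations and the reflection $\xi\mapsto-\xi$ preserve spectra, so the sets $t\pm\Lambda$ are spectra. Conversely, let $\Gamma$ be a spectrum. After a translation we may assume that $0\in\Gamma$. By (1), $\Gamma-\Gamma\subset\Lambda-\Lambda$.

By rational independence, a finite relation $\sum_jm_j\lambda_j=0$ with integer coefficients and $\sum_jm_j=0$ is trivial. Hence each nonzero element of $\Gamma$ equals $\lambda_i-\lambda_j$ for a unique pair $(i,j)$. Moreover, if $(i,j)$ and $(k,l)$ arise in this way, then $(\lambda_i-\lambda_j)-(\lambda_k-\lambda_l)\in\Lambda-\Lambda$ forces $i=k$ or $j=l$.

If two distinct pairs have the same first index, then every other pair has this first index too, since it cannot share its second index with both. Otherwise, all pairs have the same second index. Thus $\Gamma\subset\lambda_i-\Lambda$ for some $i$, or $\Gamma\subset\Lambda-\lambda_j$ for some $j$. Since $E(\Gamma)$ is complete, equality holds.

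(3) Suppose that $\mu*\tau=\mathcal L_\Omega$, where $\Omega$ is a fundamental domain of $\alpha\Z$ and $\alpha>0$. Then $\widehat\mu(m/\alpha)\widehat\tau(m/\alpha)=0$ for all integers $m\ne0$. By (1), $\widehat\mu$ has at most two zeros in $\alpha^{-1}\Z$. Therefore
$$
P=\sum_{m\in\Z}\widehat\tau(m/\alpha)\,e_{m/\alpha}
$$
is a trigonometric polynomial, and $P*\mu=1$.

The $\alpha$-periodization of $\tau$ has density $P/\alpha$. Hence $P>0$ almost everywhere, and $\tau$ has a density $u/\alpha$ with $0\le u\le P$. Since $u*\mu=\one_\Omega$, we have $(P-u)*\mu=0$ almost everywhere on $\Omega$, and $u*\mu=0$ almost everywhere outside $\Omega$. By Fubini's theorem, for $\mu$-almost every $y$,
$$
u(x-y)=P(x-y)\one_\Omega(x)\qquad\text{for almost every }x .
$$
Thus $\{u>0\}+y=\Omega$ up to a null set, for at least two values of $y$. So $\Omega$ is invariant under a nonzero translation, which is impossible for a set of finite positive measure.
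\end{proof}

\section{Fourier decay}

To keep the Fourier transform small, we spread $h$ over many new frequencies at once. Throughout this section, $\nu$, $\beta$ and $\gamma$ are as in Theorem \ref{thm:decay}, and $K=\supp\nu$. We use the theorem of Rudin and Shapiro \cite{R59}: if $N$ is a power of two, there are signs $s_1,\ldots,s_N$ with $|\sum_js_jz^j|\le\sqrt{2N}$ for $|z|=1$.

\begin{proposition}\label{prop:packet}
Let $\sigma=P\nu$ be a probability measure, where $P$ is a trigonometric polynomial that is positive on $K$. Let $V$ be a finite-dimensional space of trigonometric polynomials that contains $1$ and is closed under conjugation. Let $h\in V$ satisfy $|h|\le1/8$ on $K$, and let $\varepsilon>0$.

Then there are $N\ge1$, $M\in\R^d$, signs $s_1,\ldots,s_N$, and a trigonometric polynomial $g$ with $1/2\le g\le3/2$ on $K$, such that
$$
S=N^{-1/2}\sum_{j=1}^Ns_je_{(N+j)M}
$$
satisfies $|S|\le\sqrt2$, and $\sigma'=g\sigma$ has the following properties.
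\begin{enumerate}
\item $\int\varphi\,d\sigma'=\int\varphi\,d\sigma$ for $\varphi\in V$.
\item $\widehat{\sigma'}(jM)=0$ for $0<|j|\le N$.
\item $\langle e_{(N+j)M},\varphi\rangle_{\sigma'}=s_jN^{-1/2}\langle h,\varphi\rangle_\sigma$ for $\varphi\in V$ and $1\le j\le N$.
\item $|\widehat{\sigma'}(\xi)-\widehat\sigma(\xi)|\le\varepsilon(1+|\xi|)^{-\gamma}$ for all $\xi\in\R^d$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\gamma<\gamma'<\beta/3$. Let $N$ be a large power of two, and let $s_j$ be Rudin--Shapiro signs. Define $R$ by $N=R^{2\gamma'}$, and choose $M$ with $|M|=R/N$. The constants $C$ below do not depend on $N$.

Choose real-valued $\varphi_1,\ldots,\varphi_m\in V$ forming an orthonormal basis of $V$ in $L^2(\sigma)$. The Fourier transforms of $\varphi_i\sigma$ and $\varphi_i\varphi_{i'}\sigma$ are finite combinations of translates of $\widehat\nu$, so they are bounded by $C(1+|\xi|)^{-\beta}$. We have
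\begin{equation}\label{eq:sum}
\sum_{l=1}^{4N}(l|M|)^{-\beta}\le CNR^{-\beta}=o(N^{-1/2}),
\end{equation}
because $3\gamma'<\beta$. Hence the functions $u_{j,i}=e_{jM}\varphi_i$, $|j|\le2N$, satisfy the hypothesis of Lemma \ref{lem:solve} with $\delta=o(N^{-1/2})$.

On $K$, expand
$$
g^0=1+\overline hS+h\overline S=\sum_{j,i}c^0_{j,i}u_{j,i}
$$
by expanding $1$, $h$ and $\overline h$ in the basis $\varphi_i$. Then $\|c^0\|_1\le C\sqrt N$ and $\|c^0\|_\infty\le C$. Let $g=\sum c_{j,i}u_{j,i}$ be given by Lemma \ref{lem:solve}. As in Proposition \ref{prop:step}, $g$ is real. The equations $\langle g,u_{j,i}\rangle_\sigma=c^0_{j,i}$ give (1) for $j=0$, (2) for $0<|j|\le N$, and (3) for $j<-N$. On $K$ we have $|g^0-1|\le2\sqrt2/8<1/2$ and $|g-g^0|\le C\delta\sqrt N=o(1)$. So $1/2\le g\le3/2$ on $K$ for large $N$.

It remains to prove (4). Since $\|c-c^0\|_\infty\le C\delta$, every coefficient of $g-1$ with respect to the $u_{j,i}$ is at most $CN^{-1/2}$ in modulus. Thus
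$$
|\widehat{\sigma'}(\xi)-\widehat\sigma(\xi)|\le CN^{-1/2}\sum_{|j|\le2N}(1+|\xi-jM|)^{-\beta}.
$$
If $j_0$ minimizes $|\xi-jM|$ over $|j|\le 2N$, then $|\xi-jM|\ge|j-j_0||M|/2$ for all such $j$. By \eqref{eq:sum}, the last sum is therefore bounded. For $|\xi|\le4R$ this gives the estimate
$$
CR^{-\gamma'}\le CR^{\gamma-\gamma'}(1+|\xi|)^{-\gamma}.
$$
For $|\xi|>4R$ we have $|\xi-jM|\ge|\xi|/2$, which gives the estimate
$$
CN^{1/2}|\xi|^{-\beta}\le CR^{\gamma+\gamma'-\beta}(1+|\xi|)^{-\gamma}.
$$
Both exponents of $R$ are negative, so (4) holds for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
Enumerate $\Q^d$ as $\theta_1,\theta_2,\ldots$, and let $U_1,U_2,\ldots$ be a base of nonempty relatively open subsets of $K$. Start with $\mu_1=\nu$, $\Lambda_1=\{0\}$ and $V_0=\C$. Suppose that $\mu_n$ is a probability measure of the form considered in Proposition \ref{prop:packet}, and that $E(\Lambda_n)$ is orthonormal in $L^2(\mu_n)$.

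By the Stone--Weierstrass theorem, there is a real trigonometric polynomial $p_n$ with $p_n\le\one_{U_n}$ on $K$ and $\int p_n\,d\mu_n>0$. Put $\Theta_n=\Lambda_n\cup\{\theta_1,\ldots,\theta_n\}$, and let $V_n$ be spanned by $V_{n-1}$, $p_n$ and $E(\Theta_n-\Theta_n)$. Define
$$
f_n=e_{\theta_{\iota(n)}},\qquad r_n=f_n-\sum_{\lambda\in\Lambda_n}\langle f_n,e_\lambda\rangle_{\mu_n}e_\lambda,\qquad h_n=\frac{r_n}{8\max_K|r_n|},
$$
with $h_n=0$ if $r_n$ vanishes on $K$.

Apply Proposition \ref{prop:packet} to $\mu_n$, $V_n$, $h_n$ and $\varepsilon=2^{-n}$. Call the resulting measure $\mu_{n+1}$ and the resulting polynomial $S_n$, and let $\Lambda_{n+1}$ consist of $\Lambda_n$ and the frequencies of $S_n$. By properties (1)--(3), $E(\Lambda_{n+1})$ is orthonormal in $L^2(\mu_{n+1})$.

By property (4), the measures $\mu_n$ converge weakly to a probability measure $\mu$ on $K$ with $\widehat\mu(\xi)=O(|\xi|^{-\gamma})$. By property (1), $\int\varphi\,d\mu=\int\varphi\,d\mu_n$ for $\varphi\in V_n$. Hence $\mu(U_n)\ge\int p_n\,d\mu>0$ for all $n$, so $\supp\mu=K$. Also, $E(\Lambda)$ is orthonormal in $L^2(\mu)$ for $\Lambda=\bigcup_n\Lambda_n$.

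Fix $i$ and put $f=e_{\theta_i}$. For $m\ge i$ we have $f\in V_m$. By property (3), the orthogonal projection of $f$ onto the span of $E(\Lambda_{m+1}\setminus\Lambda_m)$ in $L^2(\mu)$ is $a_mS_m$, where $a_m=\langle f,h_m\rangle_{\mu_m}$. Since $\|S_m\|_\mu=1$, Bessel's inequality gives $\sum_{m\ge i}|a_m|^2\le1$.

Now let $\iota(n)=i$. Then $\|r_n\|_{\mu_n}=\|r_n\|_\mu$ and
$$
r_n=f-\sum_{\lambda\in\Lambda_i}\langle f,e_\lambda\rangle_\mu e_\lambda-\sum_{m=i}^{n-1}a_mS_m .
$$
Therefore $|r_n|\le1+\#\Lambda_i+\sqrt{2n}$, and
$$
|a_n|\ge\frac{\|r_n\|_\mu^2}{8\,(1+\#\Lambda_i+\sqrt{2n})}.
$$
By Lemma \ref{lem:greedy}, $f$ lies in the closed span of $E(\Lambda)$. The system $E(\Q^d)$ is complete in $L^2(\mu)$, by continuity and uniqueness of the Fourier transform. Hence $\Lambda$ is a spectrum of $\mu$.
\end{proof}

\section{Sharpness on Cantor sets with odd base}

The following proof adapts the Cauchy--Schwarz and dominated convergence argument of \cite{DLT26}. The new point is that it can be run inside an arbitrary set of positive measure.

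\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Suppose that $E(\Lambda)$ is a Fourier frame for a measure $\mu=\rho\mu_b+\mu'$, where $\mu'\perp\mu_b$ and $\rho\mu_b\ne0$. Choose a Borel set $Y\subset C_b$ with $\mu_b(Y)>0$ and $\mu'(Y)=0$, on which $\rho$ is bounded above and away from zero. Applying the frame inequalities to $f\one_Y/\rho$, we obtain $0<A\le B<\infty$ such that
\begin{equation}\label{eq:local}
A\|f\|^2\le\sum_{\lambda\in\Lambda}|\langle f,e_\lambda\rangle|^2\le B\|f\|^2\qquad\text{if }f=0\text{ outside }Y .
\end{equation}
Here and below, norms and inner products refer to $\mu_b$.

Every $x\in C_b$ has a unique digit sequence $(\eta_j)$. For $n\ge2$, let $Y_n$ be the set of points of $Y$ that stay in $Y$ under every change of the digits $\eta_{n-1}$ and $\eta_n$. Flipping digits preserves $\mu_b$, and $Y$ can be approximated in measure by sets that depend on finitely many digits. Hence $\mu_b(Y\setminus Y_n)\to0$. Define
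$$
u_n=\one_{Y_n},\qquad v_n=(-1)^{\eta_n}\one_{Y_n},\qquad w_n=(-1)^{\eta_{n-1}+\eta_n}\one_{Y_n},
$$
and put $t=t_n(\lambda)=2\pi\lambda/b^n$. The set $Y_n$ does not depend on $\eta_{n-1}$ or $\eta_n$, so we can integrate over these two digits separately. This gives numbers $G=G_n(\lambda)\ge0$ such that
\begin{align*}
|\langle u_n,e_\lambda\rangle|^2&=G\cos^2t\,\cos^2bt,\\
|\langle v_n,e_\lambda\rangle|^2&=G\sin^2t\,\cos^2bt,\\
|\langle w_n,e_\lambda\rangle|^2&=G\sin^2t\,\sin^2bt .
\end{align*}
Adding the last two identities and using \eqref{eq:local}, we get $\sum_\lambda G\sin^2t\le2B$.

Since $b$ is odd, the inequality $|\sin bs|\le b|\sin s|$ with $s=\pi/2-t$ gives $|\cos bt|\le b|\cos t|$. The lower bound in \eqref{eq:local} for $v_n$, followed by Cauchy--Schwarz, now yields
\begin{align*}
A^2\mu_b(Y_n)^2&\le\Big(\sum_{\lambda\in\Lambda}G\sin^2t\,\cos^2bt\Big)^2\\
&\le2B\sum_{\lambda\in\Lambda}G\sin^2t\,\cos^4bt
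\le2Bb^2\sum_{\lambda\in\Lambda}|\langle u_n,e_\lambda\rangle|^2\sin^2t .
\end{align*}
By the upper bound in \eqref{eq:local} for $\one_Y-u_n$, the last sum is at most
$$
2B\,\mu_b(Y\setminus Y_n)+2\sum_{\lambda\in\Lambda}|\langle\one_Y,e_\lambda\rangle|^2\sin^2(2\pi\lambda/b^n).
$$
The first term tends to zero, and so does the second, by dominated convergence. Hence $\mu_b(Y)=\lim_n\mu_b(Y_n)=0$, contrary to the choice of $Y$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL23} L.-X. An and C.-K. Lai, Arbitrarily sparse spectra for self-affine spectral measures, \emph{Anal. Math.} 49 (2023), 19--42.

\bibitem{ALZ25} L.-X. An, Q. Li and M.-M. Zhang, The generalized Fuglede's conjecture holds for a class of Cantor--Moran measures, \emph{Pacific J. Math.} 334 (2025), no.~2.

\bibitem{DHL13} X.-R. Dai, X.-G. He and C.-K. Lai, Spectral property of Cantor measures with consecutive digits, \emph{Adv. Math.} 242 (2013), 187--208.

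\bibitem{DS15} X.-R. Dai and Q. Sun, Spectral measures with arbitrary Hausdorff dimensions, \emph{J. Funct. Anal.} 268 (2015), 2464--2477.

\bibitem{DLT26} J. de Dios Pont, L. Liehr and M. A. Taylor, Cantor measures with odd base do not admit Fourier frames, arXiv:2607.08656.

\bibitem{DHL19} D. E. Dutkay, J. Haussermann and C.-K. Lai, Hadamard triples generate self-affine spectral measures, \emph{Trans. Amer. Math. Soc.} 371 (2019), 1439--1481.

\bibitem{DL14} D. E. Dutkay and C.-K. Lai, Uniformity of measures with Fourier frames, \emph{Adv. Math.} 252 (2014), 684--707.

\bibitem{FL26} S. Fan and B. Liu, Lower bounds for parameter-dependent oscillatory integrals and Fourier frames on hypersurfaces, arXiv:2610.04799.

\bibitem{FS26} X.-Y. Fu and Z.-J. Song, Rational spectra for finite Hadamard pairs and bounded spectral sets on the real line, arXiv:2607.19858.

\bibitem{FSW26} X.-Y. Fu, Z.-J. Song and W.-J. Wang, A Walsh-quotient obstruction for Fourier frames on odd reciprocal-power Bernoulli convolutions, arXiv:2607.10547.

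\bibitem{FW26} X.-Y. Fu and W.-J. Wang, Nonexistence of frame measures for separated uniform consecutive-digit Bernoulli convolutions, arXiv:2608.19676.

\bibitem{F74} B. Fuglede, Commuting self-adjoint partial differential operators and a group theoretic problem, \emph{J. Funct. Anal.} 16 (1974), 101--121.

\bibitem{GL14} J.-P. Gabardo and C.-K. Lai, Spectral measures associated with the factorization of the Lebesgue measure on a set via convolution, \emph{J. Fourier Anal. Appl.} 20 (2014), 453--475.

\bibitem{HLL13} X.-G. He, C.-K. Lai and K.-S. Lau, Exponential spectra in $L^2(\mu)$, \emph{Appl. Comput. Harmon. Anal.} 34 (2013), 327--338.

\bibitem{HW17} J. E. Herr and E. S. Weber, Fourier series for singular measures, \emph{Axioms} 6 (2017), article 7.

\bibitem{IK13} A. Iosevich and M. N. Kolountzakis, Periodicity of the spectrum in dimension one, \emph{Anal. PDE} 6 (2013), 819--827.

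\bibitem{ILLW22} A. Iosevich, C.-K. Lai, B. Liu and E. Wyman, Fourier frames for surface-carried measures, \emph{Int. Math. Res. Not.} (2022), 1644--1665.

\bibitem{JP98} P. E. T. Jorgensen and S. Pedersen, Dense analytic subspaces in fractal $L^2$-spaces, \emph{J. Anal. Math.} 75 (1998), 185--228.

\bibitem{K04} Y. Katznelson, \emph{An Introduction to Harmonic Analysis}, third edition, Cambridge University Press, 2004.

\bibitem{LW02} I. {\L}aba and Y. Wang, On spectral Cantor measures, \emph{J. Funct. Anal.} 193 (2002), 409--420.

\bibitem{LSX26} C.-K. Lai, R. Shi and Y.-H. Xie, A new type of deterministic Salem sets and its spectrality, arXiv:2609.22772.

\bibitem{LM22} N. Lev and M. Matolcsi, The Fuglede conjecture for convex domains is true in all dimensions, \emph{Acta Math.} 228 (2022), 385--420.

\bibitem{R59} W. Rudin, Some theorems on Fourier coefficients, \emph{Proc. Amer. Math. Soc.} 10 (1959), 855--859.

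\bibitem{S00} R. S. Strichartz, Mock Fourier series and transforms associated with certain Cantor measures, \emph{J. Anal. Math.} 81 (2000), 209--238.

\bibitem{T00} V. N. Temlyakov, Weak greedy algorithms, \emph{Adv. Comput. Math.} 12 (2000), 213--227.

\bibitem{W26} W.-J. Wang, Frame measure rigidity and fiber entropy for homogeneous self-similar measures, arXiv:2611.14002.

\bibitem{WT26} Z. Wang and W. Tang, Entropy and frame measures for self-similar measures, arXiv:2611.09190.

\end{thebibliography}

\end{document}
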